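# Total variation universality of random matrix spectra, and the limits of eigenvalue tests for spikes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine asymptotically the joint law of all eigenvalues of a Wigner or sample covariance matrix, possibly with subcritical spikes. The entries need only have all moments and a density with some fractional smoothness in $L^1$. This law and its Gaussian counterpart are mutually contiguous, and their likelihood ratio is asymptotically an explicit function of Chebyshev traces. Without spikes at most three traces enter, and the laws merge in total variation when the second and fourth moments are Gaussian. We also prove a four moment theorem in total variation. As a consequence we obtain the exact power envelope of all eigenvalue tests for spikes under non-Gaussian noise.

## 1. Introduction

### 1.1 Previous results

Johnstone and Onatski [JO], following Onatski, Moreira and Hallin [OMH], found the limiting likelihood ratio of the eigenvalues in Gaussian spiked models; see also [MRZ]. Below the phase transition, null and alternative are contiguous and the power envelope is explicit. The proofs start from exact Gaussian densities. The paper [JO] closes by suggesting that some conclusions may survive without Gaussianity. The best results in that direction are as follows.

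* Chung and Lee [CL] and Jung, Chung and Lee [JCL] constructed tests for non-Gaussian noise that are optimal among *linear* spectral statistics. Optimality among all eigenvalue tests was known for Gaussian noise.
* The missing bound cannot be inherited from the full matrix. With non-Gaussian noise, the entries can reveal a spike below the phase transition [PWBM].
* Classical universality theorems [TV, EPRSY, BEYY, B] concern correlation functions or particular statistics. A test is an arbitrary measurable function of all the eigenvalues.
* Chen and Li [ChL] recently proved a total variation result. If a matrix law is asymptotically indistinguishable from the GOE by polynomials of degree $C\log n$, then *after adding a fixed amount of GOE noise* its spectrum is $o(1)$-close to the GOE spectrum. They assume no independence. Their hypothesis excludes spikes of fixed size and a nonzero fourth cumulant.

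For independent entries we need no Gaussian component, and we compute the likelihood ratio when it is nontrivial. To my knowledge, even contiguity was not known for, say, Wigner matrices with uniform entries.

### 1.2 Models

Call a random variable **regular** if it is centered, has all moments, and has a density $f$ such that, for some $\alpha\in(0,1]$ and all $h$,
$$\int|f(t+h)-f(t)|\,dt\le C|h|^\alpha. \tag{1}$$
Every density of bounded variation satisfies (1), and so does the centered $\chi^2_1$ density.

The noise $X$ has independent entries with a fixed regular law of variance $1$ and fourth cumulant $\kappa$. In the symmetric model this applies above the diagonal, and the diagonal entries have a fixed regular law of variance $w$. Fix $r\ge0$. We use the model names of [JO].

* **SMD.** $Y=X/\sqrt n+M$ is symmetric $n\times n$, and $M$ has nonzero eigenvalues $\delta_1,\dots,\delta_r$.
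* **REG₀.** $Y=X/\sqrt n+M$ is $p\times n$, and $MM^T$ has nonzero eigenvalues $\theta_1,\dots,\theta_r$.
* **PCA.** $Y=\Sigma^{1/2}X/\sqrt n$ is $p\times n$, and $\Sigma-I$ has nonzero eigenvalues $\theta_1,\dots,\theta_r>0$.

In the two rectangular models, $\gamma=p/n$ converges to a limit in $(0,\infty)\setminus\{1\}$, and $\delta_j=\lim\theta_j/\sqrt\gamma$. The spike directions are deterministic and arbitrary. The model is **subcritical** if all $|\delta_j|<1$.

The **spectrum** $x=(x_1\le\dots\le x_q)$ consists of the $q=n$ eigenvalues in SMD, and of the $q=\min(p,n)$ singular values otherwise. Let $\mathbb P_n$ be its law. Let $\mathbb Q_n$ be its law for Gaussian noise (with $w=2$) and no spike.

Put $y(x)=x$ in SMD and $y(x)=(x^2-1-\gamma)/\sqrt\gamma$ otherwise. Define the polynomials $C_k$ by $C_k(2\cos t)=2\cos kt$, and set
$$\xi_k=\sum_aC_k(y(x_a))-\mathbb E_{\mathbb Q_n}\sum_aC_k(y(x_a)),\qquad k\ge1.$$
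Let $v_k=2k$ and $\mu_k=0$, with these exceptions:

* SMD: $v_1=w$, $v_2=4+2\kappa$, $\mu_2=w-2$, $\mu_4=\kappa$.
* REG₀ and PCA: $v_1=2+\kappa$, $\mu_2=\kappa$.

Finally, let
$$d_k=\sum_j\delta_j^k,\qquad \nu=\bigotimes_{k\ge1}\mathcal N(\mu_k+d_k,v_k),\qquad \nu_*=\bigotimes_{k\ge1}\mathcal N(0,2k).$$
The likelihood ratio of the first $K$ coordinates is
$$L_K(z)=\prod_{k\le K}\sqrt{\frac{2k}{v_k}}\exp\Big\{\frac{z_k^2}{4k}-\frac{(z_k-\mu_k-d_k)^2}{2v_k}\Big\}.$$

### 1.3 Results

**Theorem A.** *In each subcritical model, $\mathbb P_n$ and $\mathbb Q_n$ are mutually contiguous, and*
$$\lim_{K\to\infty}\limsup_{n\to\infty}\ \mathbb E_{\mathbb Q_n}\min\Big(1,\Big|\frac{d\mathbb P_n}{d\mathbb Q_n}-L_K(\xi)\Big|\Big)=0.$$
*Moreover $d_{TV}(\mathbb P_n,\mathbb Q_n)\to d_{TV}(\nu,\nu_*)$.*

Without spikes, this says that $d\mathbb P_n/d\mathbb Q_n=L_4(\xi)+o_P(1)$. All non-universality of the spectrum is then carried by $\xi_1,\xi_2,\xi_4$. Any property that GOE or Wishart spectra have with probability tending to one also holds for every regular noise law. If $\kappa=0$ (and $w=2$ in SMD), then $d_{TV}(\mathbb P_n,\mathbb Q_n)\to0$, whatever the third moment.

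**Theorem B (four moment theorem in total variation).** *Consider one subcritical model with two regular noise laws whose first four moments agree (the first two, on the diagonal of SMD). For some $c>0$ and all large $n$, the two laws of the spectrum are within $n^{-c}$ in total variation.*

**Corollary C (power envelope).** *Let $\mathbb P_n^0$ be the law of the spectrum with the same noise and no spike, and put $s^2=\sum_kd_k^2/v_k$. In the subcritical case,*
$$\log(d\mathbb P_n/d\mathbb P_n^0)\Rightarrow\mathcal N(-s^2/2,s^2)\quad\text{under }\mathbb P_n^0 .$$
*The best limiting power among all eigenvalue tests of asymptotic level $a\in(0,1)$ is $\Pr(\mathcal N(s,1)>z_{1-a})$, where $z_{1-a}$ is the standard normal quantile. Linear spectral statistics attain it. If some $|\delta_j|\ge1$, the best limiting power is $1$.*

For one subcritical spike,
$$s^2=-\tfrac12\log(1-\delta^2)+\begin{cases}\delta^2\big(\frac1w-\frac12\big)+\delta^4\big(\frac1{4+2\kappa}-\frac14\big)&\text{SMD},\\[2pt] \delta^2\big(\frac1{2+\kappa}-\frac12\big)&\text{REG}_0,\ \text{PCA}.\end{cases}$$
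The first term is the Gaussian answer of [JO].

Some regularity is necessary. For $\pm1$ entries and no spike, $\sum x_a^2$ is deterministic, so $\mathbb P_n\perp\mathbb Q_n$. We do not treat $\gamma\to1$ or the three two-matrix models of [JO].

### 1.4 Method

The proof uses two consequences of orthogonal invariance for a bounded spectral function smoothed by Gaussian noise.

1. Flipping the signs of eigenvectors forces each derivative in a matrix entry to gain a factor $n^{-1/2}$, at every smoothing scale (§3). This lets us build up a Gaussian component one dyadic scale at a time (§4).
2. Derivatives along cycles of entries are divided differences of the eigenvalue gradient. So that gradient is smooth, and only smooth linear statistics matter (§5).

We borrow the Lindeberg method [C, TV] in the interpolation form of [KY], and the idea of reversing the heat flow [EPRSY]. That a Gaussian component leaves only slow modes was shown by Dyson Brownian motion in [BEYY, B, ChL]. Our argument for this step is different.

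## 2. Notation and inputs

In SMD, let $\mathcal E$ be the space of symmetric $n\times n$ matrices. In the rectangular models, identify $Y$ with $\begin{pmatrix}0&Y\\Y^T&0\end{pmatrix}$, and let $\mathcal E$ be the space of these matrices. Their eigenvalues are the $\pm x_a$ and $d=|n-p|\asymp n$ zeros.

Give $\mathcal E$ the inner product $\frac12\operatorname{tr}AB$. It has an orthonormal basis $(E_e)$ indexed by entries: $E_e=\mathbf e_i\mathbf e_j^T+\mathbf e_j\mathbf e_i^T$, or $\sqrt2\,\mathbf e_i\mathbf e_i^T$ on the diagonal. We identify an array $Z=(Z_e)$ with $\sum Z_eE_e$. The letter $N$ denotes an independent standard Gaussian array or scalar. Thus $\mathbb Q_n$ is the law of the spectrum of $N/\sqrt n$.

Let $S=\operatorname{diag}(\Sigma^{1/2},I)$ and $M=0$ in PCA, and let $S=I$ otherwise. Put
$$H(Z,B)=S(Z/\sqrt n+M+B)S,\qquad D_e=SE_eS.$$
The data matrix is $H(X,0)$. We have $\partial H/\partial Z_e=n^{-1/2}D_e$, and $D_e=u_ev_e^T+v_eu_e^T$ for bounded deterministic vectors $u_e,v_e$.

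Let $J=[-2,2]$ in SMD and $J=[|1-\sqrt\gamma|,1+\sqrt\gamma]$ otherwise. Let $\bar x_a$ be the $q$ quantiles of the semicircle law, or of the Marchenko–Pastur law for singular values. The density of this law is comparable to $\operatorname{dist}(\cdot,\partial J)^{1/2}$ on $J$.

In SMD let $\mathbf m=mI$, where $-1/m=z+m$, and put $\omega=-m$. Otherwise let $\mathbf m=\operatorname{diag}(m_1I_p,m_2I_n)$, where
$$-1/m_1=z+m_2,\qquad -1/m_2=z+\gamma m_1,$$
and put $\omega=\sqrt\gamma\,m_1m_2$. We take the solutions with positive imaginary part for $\operatorname{Im}z>0$. In both cases $|\omega|\le1$ and $y(z)=\omega+1/\omega$.

Fix a large $R$. Put $\tau=0$ in SMD and $\tau=|1-\sqrt\gamma|/4$ otherwise. The function $\mathbf m$ is bounded and uniformly continuous on $\mathcal D=\{\operatorname{Im}z\ge0,\ \tau\le|z|\le R\}$.

"With overwhelming probability" (w.o.p.) means with probability $1-O(n^{-A})$ for every $A$. We write $a\prec b$ if $a\le C_\varepsilon n^\varepsilon b$ for every $\varepsilon>0$.

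We use three published results. Let $Z$ have independent centered entries with uniformly bounded moments of each order, variance $1$ off the diagonal, and a common variance of order one on it. Let $G_0(z)=(Z/\sqrt n-z)^{-1}$. The estimates (I1) and (I2) are uniform over such laws.

**(I1) Isotropic local law** ([BEKYY]; for rectangular matrices [KY], in the variable $z^2$). For $\varepsilon>0$ and bounded deterministic $u,v$, w.o.p.
$$|\langle u,(G_0(z)-\mathbf m(z))v\rangle|\le n^{-\varepsilon/4}\quad\text{for all }z\in\mathcal D\text{ with }\operatorname{Im}z\ge n^{-1+\varepsilon}.$$
The same holds if $\mathcal D$ is dilated by a constant factor.

**(I2) Rigidity** [EKYY, BEKYY]. For $\varepsilon>0$, w.o.p. the spectrum of $Z/\sqrt n$ satisfies $\max_a|x_a-\bar x_a|\le n^{-2/3+\varepsilon}$.

**(I3) Central limit theorem** [BY, LP]. For the noise of §1.2 and no spike, $\xi\Rightarrow\bigotimes\mathcal N(\mu_k,v_k)$ in finite-dimensional distributions.

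### Adding the spikes

Let $V_0(z)=M+z(I-S^{-2})$. Then $H(Z,0)-z=S(Z/\sqrt n-z+V_0)S$. The defining equations of $\mathbf m$ give the following.

* In SMD, $I+\mathbf mV_0=I-\omega M$.
* In REG₀, $(\mathbf mV_0)^2=\gamma^{-1/2}\omega M^2$.
* In PCA, $I+\mathbf mV_0$ is normal, with eigenvalues $1$ and $(1-\theta_j\omega/\sqrt\gamma)/(1+\theta_j)$.

Hence, in all three models,
$$(\det S)^2\det(I+\mathbf mV_0)=\prod_j(1-\delta_j\omega)+o(1). \tag{2}$$
In the subcritical case we also have
$$\sup_{\mathcal D}\|(I+\mathbf mV_0)^{-1}\|\le C. \tag{3}$$

**Lemma 1** (cf. [JCL]). *For spikes of any fixed size, $\xi\Rightarrow\nu$ under $\mathbb P_n$ in finite-dimensional distributions.*

*Proof.* Let $x^0$ be the spectrum of $X/\sqrt n$. On the circle $|z|=R$, with $R$ large, (I1) and (2) give, uniformly in probability,
$$\prod_a\frac{1-\omega y(x_a)+\omega^2}{1-\omega y(x_a^0)+\omega^2}=\frac{\det(H(X,0)-z)}{\det(X/\sqrt n-z)}=\prod_j(1-\delta_j\omega)+o(1).$$
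(The resolvent is Lipschitz on this circle, so (I1) extends to all of it.) Both products are holomorphic and zero-free inside the corresponding small curve around $\omega=0$. Take logarithms and compare Taylor coefficients, using $-\log(1-\omega y+\omega^2)=\sum_kC_k(y)\omega^k/k$. We get $\xi_k(x)-\xi_k(x^0)\to d_k$ in probability. Now apply (I3). ∎

Until the proof of Corollary C, the model is subcritical. Let $\sigma_0>0$ be a small constant. Call $(Z,B)$ **admissible at level** $\sigma\in[0,\sigma_0]$ if:

* the $Z_e$ are independent and centered, with $\operatorname{Var}Z_e=\operatorname{Var}X_e-\sigma^2$;
* their moments are bounded uniformly in $e,n,\sigma$;
* $B\in\mathcal E$ is deterministic, with rank at most $2r$ and $\|B\|\le2\sigma_0$.

All estimates below are uniform over admissible data. Write $\rho=\sqrt{1-\sigma^2}$, $\mathcal J=\{E\in\mathbb R:\tau\le|E|\le R-1\}$, and $\eta=n^{-1+\varepsilon}$ with $\varepsilon$ small.

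**Lemma 2.** *Let $\sigma_0$ be small enough and $(Z,B)$ admissible. Fix entries $e,e'$ and bounded deterministic vectors $u,v$. W.o.p., $H=H(Z,B)$ and $G(z)=(H-z)^{-1}$ satisfy*

(a) $\max_a|x_a-\rho\bar x_a|\le n^{-0.61}$;

(b) $|\langle u,G(E+i\eta)v\rangle|\le C$ *for all $E\in\mathcal J$.*

*This holds simultaneously for all replacements of $Z_e,Z_{e'}$ by numbers of modulus at most $n^{1/4}$.*

*Proof.* Write $H-z=S(H_0-z+V)S$, with $H_0=Z/\sqrt n$ and $V=V_0+B+V'$. Here $V'$ accounts for the replacements and w.o.p. has norm $O(n^{-1/4})$. By (I1), the resolvent $G_0$ of $H_0$ is approximated by $\mathbf m_\rho(z)=\rho^{-1}\mathbf m(z/\rho)$. For small $\sigma_0$, uniform continuity shows that (3) persists for $I+\mathbf m_\rho V$.

Choose a deterministic $\mathbf m$-invariant subspace $U$ of bounded dimension that contains $S^{-1}u$, $S^{-1}v$ and the range of $V$. The compression of $G_0$ to $U$ is $G_0^U=\mathbf m_\rho+o(1)$. The compression of $(H_0-z+V)^{-1}$ is $(I+G_0^UV)^{-1}G_0^U$, which is therefore bounded. This proves (b).

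Now let $\eta_*=n^{-0.62}$, and let $E\in\mathcal J$ be at distance at least $\eta_*$ from $\pm\rho J$. By (I2), $E$ is at distance at least $\eta_*/2$ from the eigenvalues of $H_0$. For bounded real $u'\in U$, the spectral theorem gives
$$|\langle u',(G_0(E)-G_0(E+i\eta_*))u'\rangle|\le3\operatorname{Im}\langle u',G_0(E+i\eta_*)u'\rangle=o(1),$$
because $\mathbf m_\rho(E)$ is real. So $G_0^U(E)=\mathbf m_\rho(E)+o(1)$, and $H-E$ is invertible.

The same holds when the spikes, $B$ and $V'$ are all multiplied by any $t\in[0,1]$. By continuity in $t$, every $x_a$ lies within $\eta_*$ of $\rho J$. Finally, $H-H_0$ has bounded rank and $\bar x_{a+1}-\bar x_a=O(n^{-2/3})$. Interlacing and (I2) now give (a). ∎

## 3. Symmetry makes derivatives small

Let $F$ be any measurable function of the spectrum with $|F|\le1$. For $0<\sigma\le\sigma_0$ put
$$\Phi(H)=\mathbb EF(H+\sigma N/\sqrt n).$$
The tensor $\nabla^k\Phi$ is $(\sqrt n/\sigma)^k$ times the expectation of $F$ against the $k$-th Hermite tensor of $N$. Bessel's inequality therefore gives
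$$\|\nabla^k\Phi(H)\|_{HS}\le\sqrt{k!}\,(\sqrt n/\sigma)^k. \tag{4}$$

In SMD, let $\Pi_a$ project on the $a$-th eigenvector of $H$. In the rectangular models, let $\Pi_a$ project on the plane spanned by the $a$-th left and right singular vectors. Let $\Pi_0$ project on the remaining $d$ dimensions, which lie in one block. In SMD, omit all terms involving $\Pi_0$.

Consider the group of matrices $O=\sum_{a\ge1}\pm\Pi_a+O_0$, where $O_0$ is orthogonal on the range of $\Pi_0$. Conjugation by $O$ preserves $\mathcal E$ and $\Phi$, and it fixes $H$. So it fixes the tensor $\nabla^k\Phi(H)$. If $\overline T$ denotes the Haar average of a tensor $T$ over this group, then
$$n^{-k/2}|\nabla^k\Phi(H)[T]|\le\sqrt{k!}\,\sigma^{-k}\|\overline T\|_{HS}. \tag{5}$$

For $(Z,B)$ admissible at level $\sigma$, let $\varphi_e(t)$ be the expectation of $\Phi(H(Z,B))$ with $Z_e$ replaced by $t$.

**Lemma 3.** *For $k\le5$, $\ |\varphi_e^{(k)}(t)|\prec(\sigma\sqrt n)^{-k}(1+|t|)^{10}$.*

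*Proof.* Let $|t|\le n^{1/4}$. Work on the event of Lemma 2 for the vectors $u=u_e$ and $v=v_e$. Put
$$A(E)=\operatorname{Im}G(E+i\eta)+\operatorname{Im}G(-E+i\eta).$$
Since $A(x_a)\ge\Pi_a/\eta$, Lemma 2 gives $|\Pi_au|^2+|\Pi_av|^2\le C\eta$ for $a\ge1$. Therefore $\sum_{a\ge1}\langle u',\Pi_av'\rangle^2\le C\eta$ for $u',v'\in\{u,v\}$.

For Haar distributed $O$, it follows that $\langle u',Ov'\rangle$ has $L^j$ norm $O(\sqrt\eta)$ for each $j$. This uses Khintchine's inequality for the signs, and the moments of a coordinate on the sphere of $\mathbb R^d$ for $O_0$. Consequently
$$\big\|\overline{D_e^{\otimes k}}\big\|^2=\mathbb E_O\langle D_e,OD_eO^T\rangle^k=\mathbb E_O\big(\langle u,Ou\rangle\langle v,Ov\rangle+\langle u,Ov\rangle\langle v,Ou\rangle\big)^k\le C\eta^k.$$
By (5), the $k$-th derivative in $Z_e$ is $O(\eta^{k/2}\sigma^{-k})$.

Off the event, or if $|t|>n^{1/4}$, use the bound $C\sigma^{-k}$ from (4). In the latter case $n^{k/2}\le|t|^{10}$. ∎

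The next lemma gains a further factor $n$ over summing Lemma 3 term by term. It is what allows rough densities.

**Lemma 4.** *Suppose also that $(Z_e,g_e)$ are independent pairs with $\mathbb Eg_e=\mathbb Eg_eZ_e=0$ and $\|g_e\|_{L^4}\le\beta$. Then*
$$\sigma^2\Big|\sum_e\mathbb E\,g_e\varphi_e''(Z_e)\Big|\prec\beta.$$

*Proof.* Let $T=\sum_eg_eD_e\otimes D_e$, and let $\Omega$ be the event in Lemma 2(a). The left side equals $\sigma^2n^{-1}|\mathbb E\nabla^2\Phi(H)[T]|$. By (4), $\Omega^c$ contributes $O(\beta)$. By (5), it suffices to prove $\mathbb E\|\overline T\|^21_\Omega\prec\beta^2$.

*Reduction to pairings.* View $T$ as a tensor with four vector slots, and decompose it by $\Pi_{a_1}\otimes\dots\otimes\Pi_{a_4}$. Averaging kills a component unless every label occurs an even number of times. The component $(0,0,0,0)$ vanishes because $\Pi_0D_e\Pi_0=0$.

On any other surviving component, averaging acts as $\mathcal P\otimes\mathcal P$, for a pairing of the slots that matches equal labels. Here
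$$\mathcal P=\sum_{a\ge1}\Pi_a\otimes\Pi_a+d^{-1}|\Pi_0\rangle\langle\Pi_0|$$
is an orthogonal projection on two-slot tensors, and $|\Pi_0\rangle$ is $\Pi_0$ viewed as such a tensor. Summing over the three pairings $\pi$,
$$\|\overline T\|^2\le C\sum_\pi\langle T^\pi,(\mathcal P\otimes\mathcal P)T^\pi\rangle,$$
where $T^\pi$ is $T$ with its slots reordered according to $\pi$.

*A smooth majorant.* Take a smooth $\chi$ supported in $(-\tau,\tau)$ with $\chi(0)=1$. Set
$$\mathcal B=2\eta\int_{\mathcal J}A(E)\otimes A(E)\,dE+d^{-1}|\chi(H)\rangle\langle\chi(H)|,$$
omitting the last term in SMD. Always $\mathcal B\ge0$. The integral is diagonal in the product eigenbasis, and $A(E)\ge\Pi_a/(2\eta)$ when $|E-x_a|\le\eta$. Also $\chi(H)=\Pi_0$ on $\Omega$. So $\mathcal B\ge\mathcal P$ on $\Omega$, and
$$\mathbb E\|\overline T\|^21_\Omega\le C\sum_{e,e'}\mathbb E\,g_eg_{e'}b_{ee'}(Z).$$
Each $b_{ee'}$ is a sum of boundedly many products of two factors $\langle u\otimes u',\mathcal B\,v\otimes v'\rangle$, with all vectors among $u_e,v_e,u_{e'},v_{e'}$.

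*Estimating the sum.* We have $\partial_eG=-n^{-1/2}GD_eG$. By Fourier inversion, $j$-th derivatives of $\chi(H)$ in the entries have norm $O(n^{-j/2})$. So on the event of Lemma 2, derivatives of $b_{ee'}$ of order $j\le4$ in $(Z_e,Z_{e'})$ are $O(\eta^2n^{-j/2})$. They are always $O(n^C)$. After averaging over the other entries, they are thus bounded by
$$C\eta^2n^{-j/2}(1+|Z_e|)^C(1+|Z_{e'}|)^C.$$
The terms with $e=e'$ total $O(n^2\eta^2\beta^2)$.

For $e\ne e'$, apply Taylor's formula with second-order remainder in each of the two variables. Terms affine in either variable have expectation zero against $g_eg_{e'}$. The remainder involves $\partial_e^2\partial_{e'}^2$ and contributes $O(\eta^2n^{-2}\beta^2)$. There are $O(n^4)$ such pairs. The whole sum is $O(n^{2\varepsilon}\beta^2)$. ∎

## 4. Creating a Gaussian component

Let $\mathcal R_s\varphi=\varphi-\frac s2\varphi''+\frac{s^2}8\varphi''''$. On polynomials of degree at most $4$, $\mathcal R_s$ inverts convolution with $\mathcal N(0,s)$.

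**Lemma 5.** *Let $X$ be a regular random variable. There is $c>0$ such that, for small $\sigma_0$, large $n$ and every $\sigma\in(0,\sigma_0]$, there is a pair $(Z_\sigma,g_\sigma)$ with the following properties.*

(i) *The law of $Z_\sigma$ is at most twice the law of $X$. Also $\mathbb EZ_\sigma=0$, $\mathbb EZ_\sigma^2=\mathbb EX^2-\sigma^2$, $\mathbb Eg_\sigma=\mathbb Eg_\sigma Z_\sigma=0$ and $\|g_\sigma\|_4\le n^{-c}$.*

(ii) *Suppose $|\varphi|\le1$ and $|\varphi^{(k)}(t)|\le A(\sigma\sqrt n)^{-k}(1+|t|)^{10}$ for $k\le5$, where $A\ge1$. Then*
$$\mathbb E\varphi(Z_\sigma)=\mathbb E\mathcal R_{\sigma^2}\varphi(X)+\tfrac{\sigma^2}2\,\mathbb Eg_\sigma\varphi''(Z_\sigma)+O(An^{-2-c}).$$

(iii) *If $\sigma\ge n^{-1/20}$ or $\sigma\le n^{-3/\alpha}$, then $d_{TV}(Z_\sigma,X)\le C\sigma^2$, and $Z_\sigma+\sigma N$ has the same first four moments as $X$.*

*Proof.* **The two extreme ranges.** Fix a bounded interval $I$ with $\Pr(X\in I)>0$. The Gram matrix of $1,t,\dots,t^4$ in $L^2(I,f\,dt)$ is invertible. So there is a polynomial $\zeta$, of size $O(\sigma^2)$ on $I$, such that the density $(1+\zeta1_I)f$ integrates every polynomial $P$ of degree at most $4$ to $\mathbb E\mathcal R_{\sigma^2}P(X)$. Let $Z_\sigma$ have this density and put $g_\sigma=0$. Then (i) and (iii) hold.

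If $\sigma\ge n^{-1/20}$, Taylor expansion at $0$ proves (ii) with error $CA(\sigma\sqrt n)^{-5}\le CAn^{-9/4}$.

If $\sigma\le n^{-3/\alpha}$, Lagrange interpolation gives absolute constants $c_j$, with sum $1$, such that
$$\mathcal R_{\sigma^2}\varphi(t)=\sum_{j=0}^4c_j\varphi(t+j\sigma)+O\big(An^{-5/2}(1+|t|)^{10}\big).$$
By (1) and (iii), $\mathbb E\varphi(X+j\sigma)$ and $\mathbb E\varphi(Z_\sigma)$ both equal $\mathbb E\varphi(X)+O(n^{-3})$. This proves (ii).

**The middle range.** Partition $\mathbb R$ into intervals $I$ of length $\ell=C_0\sigma$, where $C_0$ is a large constant. Let $\bar f$ be the average of $f$ on each interval. By (1), $\|f-\bar f\|_1\le C\ell^\alpha$.

On each $I$ with $\int_I\min(f,\bar f)\ge\frac12\int_If>0$, normalize $\min(f,\bar f)1_I$ to a probability law. Call these laws *good components*. Their densities are at most $2/\ell$. Regard the rest of $f$ as a mixture of point masses, the *bad components*. Their total weight is
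$$b\le2\int(f-\bar f)_+\le C\ell^\alpha.$$

Choose a component according to its weight, and let $U$ be its mean. Put $g_\sigma=1$ on bad components and $g_\sigma=a_1+a_2\tanh U$ on good ones. The conditions $\mathbb Eg_\sigma=\mathbb Eg_\sigma U=0$ form a linear system for $(a_1,a_2)$ with right side $O(\sqrt b)$. As $\ell\to0$, its matrix tends to the invertible matrix
$$\begin{pmatrix}1&\mathbb E\tanh X\\0&\mathbb EX\tanh X\end{pmatrix}.$$
So $a_1,a_2=O(\sqrt b)$. It follows that $|g_\sigma|\le1$ and $\|g_\sigma\|_4\le Cb^{1/4}\le Cn^{-\alpha/80}$.

For a component $\lambda$ put $s=\sigma^2(1-g_\sigma)\in[0,2\sigma^2]$. We construct a law $\lambda'$ with
$$\int P\,d\lambda'=\int\mathcal R_sP\,d\lambda\qquad(\deg P\le4).$$
For a bad component $s=0$, and we take $\lambda'=\lambda$. For a good component we take $\lambda'=(1+\zeta)\lambda$ with $\zeta$ a polynomial, as before. By compactness, the Gram matrices of probability densities bounded by $2$ on $[0,1]$ are uniformly invertible. After rescaling, this gives $|\zeta|\le Cs/\ell^2\le1/2$ on $I$, if $C_0$ is large.

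Given the component, draw $Z_\sigma$ from $\lambda'$. The law $\lambda'$ has the same mean as $\lambda$, and its second moment is smaller by $s$. So (i) holds.

Taylor expansion on $I$ gives the following, with errors to be multiplied by $(1+|U|)^{10}$:
$$\int\varphi\,d\lambda'=\int\mathcal R_s\varphi\,d\lambda+O(An^{-5/2})=\int\mathcal R_{\sigma^2}\varphi\,d\lambda+\frac{\sigma^2g_\sigma}2\int\varphi''d\lambda'+O\big(An^{-5/2}+An^{-2}|g_\sigma|\big).$$
In the last step we replaced $\int\varphi''d\lambda$ by $\int\varphi''d\lambda'$. Since the means agree, these differ by at most $C\ell^2\sup_I|\varphi''''|$. Averaging over components proves (ii). ∎

Apply Lemma 5 independently to each entry, and write $Z_\sigma$ also for the resulting array. Let $\mathbb P_{n,\sigma}$ be the law of the spectrum of $H(Z_\sigma+\sigma N,0)$. For any array $Z$,
$$H(Z+\sigma N,0)\overset{d}=H(Z,B)+\sigma N/\sqrt n. \tag{6}$$
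Here $B=0$ except in PCA. In PCA, $B=\sigma n^{-1/2}(I-\Sigma^{-1})^{1/2}N'$ for an independent Gaussian $p\times n$ matrix $N'$, as one checks by comparing covariances. As an element of $\mathcal E$, this $B$ has rank at most $2r$, and $\|B\|\le2\sigma$ w.o.p.

**Proposition 6.** *For some $c>0$ and all large $n$, $d_{TV}(\mathbb P_n,\mathbb P_{n,\sigma_0})\le n^{-c}$.*

*Proof.* If $\sigma\le n^{-3/\alpha}$, then (1) and Lemma 5(iii) give $d_{TV}(\mathbb P_n,\mathbb P_{n,\sigma})\le Cn^2\sigma^\alpha\le C/n$. There are $O(\log n)$ dyadic scales between this range and $\sigma_0$. So it suffices to prove $d_{TV}(\mathbb P_{n,\sigma},\mathbb P_{n,2\sigma})\prec n^{-c}$ uniformly for $\sigma\le\sigma_0/2$.

Put $Z'=Z_{2\sigma}+\sqrt3\sigma N$. Use (6) and condition on $B$. We must compare $\mathbb E\Phi(H(Z_\sigma,B))$ with $\mathbb E\Phi(H(Z',B))$, uniformly in $|F|\le1$.

Let $Z^t_e$ equal $Z'_e$ with probability $t$ and $Z_{\sigma,e}$ otherwise, independently over $e$. This array is admissible at level $\sigma$. Defining $\varphi_e$ from $Z^t$, we have
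$$\frac d{dt}\mathbb E\Phi(H(Z^t,B))=\sum_e\big[\mathbb E\varphi_e(Z'_e)-\mathbb E\varphi_e(Z_{\sigma,e})\big]. \tag{7}$$

By Lemma 3, we may apply Lemma 5(ii) with $A=C_\varepsilon n^\varepsilon$. Apply it to $\varphi_e$ at scale $\sigma$, and to $\tilde\varphi_e=\mathbb E\varphi_e(\cdot+\sqrt3\sigma N)$ at scale $2\sigma$. The identity $\mathcal R_{4\sigma^2}\tilde\varphi=\mathcal R_{\sigma^2}\varphi$ holds for polynomials of degree at most $4$. By Taylor's formula it holds for $\varphi_e$ with error $O(An^{-5/2})$, after averaging over $X_e$. Hence the $e$-th term of (7) is
$$2\sigma^2\,\mathbb Eg_{2\sigma,e}\varphi_e''(Z_e')-\tfrac{\sigma^2}2\,\mathbb Eg_{\sigma,e}\varphi_e''(Z_{\sigma,e})+O(An^{-2-c}).$$

The first two terms equal $\sigma^2\mathbb Eg_e^t\varphi_e''(Z_e^t)$. Here $g_e^t$ is $2g_{2\sigma,e}/t$ or $-g_{\sigma,e}/(2(1-t))$, according to which variable was selected. We have $\mathbb Eg^t_e=\mathbb Eg^t_eZ^t_e=0$ and
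$$\|g_e^t\|_4\le Cn^{-c}\,(t(1-t))^{-3/4}.$$
By Lemma 4, the absolute value of (7) is $\prec n^{-c}(t(1-t))^{-3/4}$. Integrate over $t\in(0,1)$. ∎

**Proof of Theorem B.** Apply Proposition 6 to both noise laws, with a common $\sigma_0$. By Lemma 5(iii), the two arrays $Z_{\sigma_0}$ have four matching moments off the diagonal and two on it. Interpolate between them as in (7), and expand each $\varphi_e$ at $0$. By Lemma 3, the total error is $\prec n^2\cdot n^{-5/2}+n\cdot n^{-3/2}$. ∎

## 5. Only smooth linear statistics matter

From now on $\sigma=\sigma_0$ and $\rho=\sqrt{1-\sigma_0^2}$. Define
$$\mathcal KF(H)=\mathbb EF(\rho H+\sigma_0N/\sqrt n).$$
By orthogonal invariance, $\mathcal K$ is a Markov kernel on spectra. It is reversible for $\mathbb Q_n$. Let $\widehat{\mathbb P}_n$ be the law of the spectrum of $\rho^{-1}H(Z_{\sigma_0},B)$, with $B$ as in (6). Then $\mathbb P_{n,\sigma_0}=\widehat{\mathbb P}_n\mathcal K$.

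By Lemma 2(a), and because the entries have densities, the convex set
$$\mathcal G=\{x_1<\dots<x_q:\ \max_a|x_a-\bar x_a|\le n^{-0.6}\}$$
has probability tending to one under $\mathbb P_n$, $\widehat{\mathbb P}_n$ and $\mathbb Q_n$.

Fix $|F|\le1$ and $x\in\mathcal G$, and put $h_a=\partial_{x_a}\mathcal KF(x)$. For distinct indices, define the divided difference
$$h[a_0,\dots,a_k]=\sum_{i=0}^k\frac{h_{a_i}}{\prod_{j\ne i}(x_{a_i}-x_{a_j})}.$$
Constants below do not depend on $F$, $x$ or $n$.

**Lemma 7.** *We have $\sum_ah_a^2\le Cn$. For each $k\ge2$,*
$$\sum_{a_0,\dots,a_k\ \mathrm{distinct}}h[a_0,\dots,a_k]^2\le C(k)\,n^{k+1}.$$

*Proof.* Restrict $\mathcal KF$ to symmetric $q\times q$ matrices $A$, padded with zeros in the rectangular models. Near $\operatorname{diag}(x)$, the spectrum is the list of eigenvalues of $A$. The first bound is then (4) for the gradient.

Add $t_i$ to the two symmetric positions $(a_i,a_{i+1})$ of $\operatorname{diag}(x)$, for $i=0,\dots,k$, where $a_{k+1}=a_0$. Modulo the ideal generated by the $t_i^2$,
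$$\det(z-A)=\prod_a(z-x_a)-2t_0\cdots t_k\prod_{a\notin\{a_0,\dots,a_k\}}(z-x_a).$$
Simple roots are analytic in the coefficients. So, modulo the same ideal, $x_{a_i}$ moves by $2t_0\cdots t_k/\prod_{j\ne i}(x_{a_i}-x_{a_j})$, and the other roots stay fixed. Therefore
$$\partial_{t_0}\cdots\partial_{t_k}\mathcal KF\big|_{t=0}=2h[a_0,\dots,a_k].$$
Distinct index tuples give distinct tuples of directions, drawn from an orthogonal family of constant norm. Now apply (4) at order $k+1$. ∎

**Lemma 8.** *There is a function $\psi$ on the $n^{-0.6}$-neighborhood of $J$ with $\|\psi\|_{C^{15}}\le C$ and $\sum_a(h_a-\psi(x_a))^2\le C$.*

*Proof.* Take $k=67$ and $\ell_j=2^{-j}|J|$ for $0\le j\le j_*$, where $\ell_{j_*}\asymp n^{-1/2}$. For $t$ in the grid of spacing $\ell_j$ in $J$, let $I_{j,t}=[t-3\ell_j,t+3\ell_j]$. Since $x\in\mathcal G$, each subinterval of $J$ of length $\ell\gtrsim n^{-1/2}$ contains at least $cn\ell^{3/2}$ of the $x_a$.

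*Local polynomials.* Average Lemma 7 over $k$-tuples of distinct nodes in $I_{j,t}$. This gives nodes $a_1,\dots,a_k$ with
$$\sum_{a\notin\{a_1,\dots,a_k\}}h[a,a_1,\dots,a_k]^2\le Cn\ell_j^{-3k/2}.$$
Let $P_{j,t}$ be the polynomial of degree less than $k$ that interpolates $h$ at these nodes. Newton's formula says that $h_a-P_{j,t}(x_a)=h[a,a_1,\dots,a_k]\prod_i(x_a-x_{a_i})$. Hence
$$\sum_{x_a\in I_{j,t}}(h_a-P_{j,t}(x_a))^2\le Cn\ell_j^{k/2}. \tag{8}$$

Every polynomial $P$ of degree less than $k$ satisfies
$$\sup_{I_{j,t}}P^2\le\frac C{n\ell_j^{3/2}}\sum_{x_a\in I_{j,t}}P(x_a)^2. \tag{9}$$
To see this, take $k$ subintervals of $I_{j,t}\cap J$ whose lengths and separations are comparable to $\ell_j$. In each, choose the $x_a$ that minimizes $|P|$. Then use Lagrange interpolation at these points.

If $|t-t'|\le3\ell_j$, then $I_{j,t}\subset I_{j-1,t'}$. So (8) and (9) give
$$\sup_{I_{j,t}}|P_{j,t}-P_{j-1,t'}|\le C\ell_j^{(k-3)/4}=C\ell_j^{16}.$$

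*Gluing.* Let $(\chi_{j,t})_t$ be a smooth partition of unity on the $\ell_j/3$-neighborhood of $J$. Take $\chi_{j,t}$ supported within $\ell_j$ of $t$, with $i$-th derivative $O(\ell_j^{-i})$. Put $\psi^{[j]}=\sum_t\chi_{j,t}P_{j,t}$. On that neighborhood,
$$\psi^{[j]}-\psi^{[j-1]}=\sum_{t,t'}\chi_{j,t}\chi_{j-1,t'}(P_{j,t}-P_{j-1,t'}),$$
which has $C^{15}$ norm $O(\ell_j)$. The function $\psi^{[0]}$ is bounded in $C^{15}$ by (8), (9) and $\sum h_a^2\le Cn$. So $\psi=\psi^{[j_*]}$ is bounded in $C^{15}$. By (8), its total squared error is at most $Cn\ell_{j_*}^{k/2-1}\le C$. ∎

Take a smooth $\chi_1$ equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[1,\infty)$. Define truncated Chebyshev statistics by
$$\psi_k(x)=C_k(y(x))\,\chi_1\big(k^2(|y(x)|-2)\big),\qquad \Xi_k=\sum_a\psi_k(x_a)-\mathbb E_{\mathbb Q_n}\sum_a\psi_k(x_a).$$
The $\psi_k$ are supported in a fixed compact set. The polynomials $C_k$ are uniformly bounded on $|y|\le2+k^{-2}$, so Markov's inequality for polynomials gives $\|\psi_k\|_{C^j}=O(k^{2j})$. Regard $\Xi=(\Xi_k)$ as an element of the Hilbert space $\mathcal S$ of sequences with $\|z\|^2=\sum_kk^{-28}z_k^2<\infty$.

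**Proposition 9.** *There is $C_*$ such that, for all $|F|\le1$ and $x,x'\in\mathcal G$,*
$$|\mathcal KF(x)-\mathcal KF(x')|\le C_*\|\Xi(x)-\Xi(x')\|+Cn^{-0.1}.$$

*Proof.* Note that $\sum_a(x_a-x_a')^2\le4n^{-0.2}$. Apply Lemma 8 at any point of the segment from $x'$ to $x$, and let $\Psi'=\psi$. By Cauchy–Schwarz and Taylor's formula, the derivative of $\mathcal KF$ along the segment is
$$\sum_ah_a(x_a-x_a')=\sum_a[\Psi(x_a)-\Psi(x_a')]+O(n^{-0.1}).$$
Substitute $y=2\cos t$ and expand in a cosine series. On $J$ we get $\Psi=c_0+\sum_kc_k\psi_k$, with $\sum_kk^{28}c_k^2\le C$.

Both sides of this identity are Lipschitz near $J$. Only $O(n^{0.1})$ coordinates lie outside $J$, each by at most $n^{-0.6}$. So the last sum over $a$ equals
$$\sum_kc_k(\Xi_k(x)-\Xi_k(x'))+O(n^{-0.5}).$$
Apply Cauchy–Schwarz and integrate along the segment. ∎

**Lemma 10.** *Under $\widehat{\mathbb P}_n$ and under $\mathbb Q_n$ we have $\mathbb E\,\Xi_k^2\le Ck^{24}$. Hence $\Xi$ is tight in $\mathcal S$ under both.*

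*Proof.* Let $W=Z_{\sigma_0}/\rho$ or $W=N$, and put $\Theta(W)=\operatorname{tr}e^{iuW/\sqrt n}$ for real $u$. We claim that
$$\mathbb E|\Theta(W)-\mathbb E\Theta(N)|^2\le C(1+|u|)^8. \tag{10}$$
Duhamel's formula gives $|\partial_e^j\Theta|\le C|u|^jn^{-j/2}$. Also $\sum_e|\partial_e\Theta|^2\le Cu^2$.

*Variance.* Let $\Theta^e$ and $\Theta_1^e$ be $\Theta$ and $\partial_e\Theta$ evaluated with $W_e=0$. Then
$$|\Theta-\Theta^e|\le|W_e||\Theta_1^e|+Cu^2W_e^2/n,\qquad |\Theta_1^e|\le|\partial_e\Theta|+Cu^2|W_e|/n.$$
Since $\Theta^e_1$ is independent of $W_e$, the Efron–Stein inequality gives $\operatorname{Var}\Theta\le C(u^2+u^4)$.

*Mean.* Interpolate between $N$ and $W$ as in (7), and Taylor expand. The first two moments agree off the diagonal. The diagonal terms and all fourth-order errors total $O(u^2+u^4)$. What remains is a constant multiple of $\sum_e\mathbb E\,\partial_e^3\Theta$, summed over off-diagonal $e=(i,j)$.

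Up to a constant factor, $\partial_e^3\Theta$ is $u^3n^{-3/2}$ times an average of $\operatorname{tr}(U_1E_eU_2E_eU_3E_e)$, where the $U_l$ are unitary and do not depend on $e$. In each monomial of this trace the index $i$ occurs three times. So some factor is an $(i,j)$ or $(j,i)$ entry. Since $\sum_{ij}|(U_l)_{ij}|\le Cn^{3/2}$, the sum over $e$ is $O(|u|^3)$. This proves (10).

By Fourier inversion and (10), the bound $\|\Xi_k\|_{L^2}\le C\|\psi_k\|_{C^6}\le Ck^{12}$ holds for the spectrum of $W/\sqrt n$. (In the rectangular models $\psi_k$ is even, so $\sum_a\psi_k(x_a)$ is half a trace plus a constant.) By interlacing, a perturbation of bounded rank changes $\Xi_k$ by at most $C\|\psi_k'\|_{L^1}\le Ck^2$. This proves the moment bound.

It follows that $\mathbb E\sum_kk^{-26}\Xi_k^2\le C$. The sublevel sets of this sum are compact in $\mathcal S$, which gives tightness. ∎

## 6. Proofs of Theorem A and Corollary C

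**Proof of Theorem A.** For fixed $k$ and large $n$, $\Xi_k-\xi_k$ is constant on $\mathcal G$. This constant tends to $0$, because under $\mathbb Q_n$ the variable $\Xi_k$ is centered with bounded variance, while $\xi_k\Rightarrow\mathcal N(0,2k)$. By Lemmas 1 and 10:

* under $\mathbb Q_n$, $\Xi\Rightarrow\nu_*$ in $\mathcal S$;
* under $\mathbb P_n$, $\Xi\Rightarrow\nu$ in finite-dimensional distributions.

All $v_k$ are positive, since a law with a density has $\kappa>-2$. The $d_k$ decay geometrically. So $\nu$ and $\nu_*$ are equivalent, and $L_K\to L:=d\nu/d\nu_*$ in $L^1(\nu_*)$. Write $\Lambda_n=d\mathbb P_n/d\mathbb Q_n$, which exists because the data matrix has a density.

For $|F|\le1$ define
$$F^\sharp(z)=\min\Big(1,\ \inf_{x\in\mathcal G}\{\mathcal KF(x)+C_*\|z-\Xi(x)\|\}\Big).$$
This function is $C_*$-Lipschitz on $\mathcal S$ and bounded by $1$. Proposition 9 gives
$$|\mathcal KF-F^\sharp(\Xi)|\le Cn^{-0.1}\quad\text{on }\mathcal G. \tag{11}$$

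Fix $\varepsilon>0$ and any subsequence of $n$.

*Step 1: approximation by a tilt of $\mathbb Q_n$.* By Lemma 10, along a further subsequence $\Xi\Rightarrow\hat\nu$ under $\widehat{\mathbb P}_n$, for some law $\hat\nu$. The measure $\nu_*$ has full support in $\mathcal S$. Approximate $\hat\nu$ by finitely many atoms, and each atom by a continuous bump times $\nu_*$. This gives a bounded continuous probability density $\lambda$ such that
$$\Big|\int\phi\,d\hat\nu-\int\phi\lambda\,d\nu_*\Big|\le\varepsilon$$
for all $C_*$-Lipschitz $\phi$ bounded by $1$. Weak convergence is uniform over this class of $\phi$. So Proposition 6 and (11) give
$$\sup_{|F|\le1}\big|\mathbb E_{\mathbb P_n}F-\mathbb E_{\mathbb Q_n}[\lambda(\Xi)\,\mathcal KF]\big|\le\varepsilon+o(1).$$
By reversibility of $\mathcal K$, this says that
$$\|\Lambda_n-\mathcal K(\lambda\circ\Xi)\|_{L^1(\mathbb Q_n)}\le\varepsilon+o(1).$$

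*Step 2: the tilt is a function of $\Xi$.* Apply (11) to $F=\lambda(\Xi)/\|\lambda\|_\infty$. On $\mathcal G$ we get $\mathcal K(\lambda\circ\Xi)=\phi_n(\Xi)+o(1)$, where the $\phi_n$ are uniformly bounded and uniformly Lipschitz. By Arzelà–Ascoli, along a further subsequence they converge uniformly on compact sets to a bounded Lipschitz function $\phi$. By tightness,
$$\|\Lambda_n-\phi(\Xi)\|_{L^1(\mathbb Q_n)}\le\varepsilon+o(1). \tag{12}$$

*Step 3: identification.* Test (12) against bounded continuous functions of finitely many $\Xi_k$, and pass to the limit. This gives $\|L-\phi\|_{L^1(\nu_*)}\le\varepsilon$. Hence, along the subsequence,
$$\limsup_n\ \mathbb E_{\mathbb Q_n}\min(1,|\Lambda_n-L_K(\xi)|)\le2\varepsilon+\|L-L_K\|_{L^1(\nu_*)}.$$
Both $\varepsilon$ and the initial subsequence were arbitrary. Letting $K\to\infty$ proves the displayed assertion of the theorem.

In particular, the law of $\Lambda_n$ under $\mathbb Q_n$ converges to the law of $L$ under $\nu_*$. Since $L>0$ and $\int L\,d\nu_*=1$, Le Cam's first lemma gives mutual contiguity. Finally,
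$$d_{TV}(\mathbb P_n,\mathbb Q_n)=\mathbb E_{\mathbb Q_n}(1-\Lambda_n)_+\to\int(1-L)_+\,d\nu_*=d_{TV}(\nu,\nu_*).\qquad∎$$

**Proof of Corollary C.** Let $\nu^0=\bigotimes\mathcal N(\mu_k,v_k)$. In the subcritical case, apply Theorem A to both $\mathbb P_n$ and $\mathbb P_n^0$. Their densities with respect to $\mathbb Q_n$ converge jointly in law to $d\nu/d\nu_*$ and $d\nu^0/d\nu_*$. So under $\mathbb P^0_n$, the log likelihood ratio converges to the law under $\nu^0$ of
$$\log\frac{d\nu}{d\nu^0}(z)=\sum_k\Big(\frac{d_k(z_k-\mu_k)}{v_k}-\frac{d_k^2}{2v_k}\Big).$$
This law is $\mathcal N(-s^2/2,s^2)$. The Neyman–Pearson lemma and Le Cam's third lemma give the envelope.

For spikes of any size, Lemma 1 shows that the test based on $\sum_{k\le K}d_k\xi_k/v_k$ has limiting power $\Pr(\mathcal N(s_K,1)>z_{1-a})$, where $s_K^2=\sum_{k\le K}d_k^2/v_k$. Letting $K\to\infty$ slowly with $n$ attains the envelope. If some $|\delta_j|\ge1$, then $d_k\ge1$ for all even $k$. So $s_K\to\infty$ and the power tends to $1$. ∎

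## References

[B] P. Bourgade, Extreme gaps between eigenvalues of Wigner matrices, *J. Eur. Math. Soc.* 24 (2022).

[BEKYY] A. Bloemendal, L. Erdős, A. Knowles, H.-T. Yau, J. Yin, Isotropic local laws for sample covariance and generalized Wigner matrices, *Electron. J. Probab.* 19 (2014).

[BEYY] P. Bourgade, L. Erdős, H.-T. Yau, J. Yin, Fixed energy universality for generalized Wigner matrices, *Comm. Pure Appl. Math.* 69 (2016).

[BY] Z. Bai, J. Yao, On the convergence of the spectral empirical process of Wigner matrices, *Bernoulli* 11 (2005).

[C] S. Chatterjee, A generalization of the Lindeberg principle, *Ann. Probab.* 34 (2006).

[ChL] X. Chen, S. Li, Low-degree hardness rules out eigenvalue tests but not eigenvector tests, arXiv:2611.34728.

[CL] H. W. Chung, J. O. Lee, Weak detection in the spiked Wigner model, arXiv:1809.10827.

[EKYY] L. Erdős, A. Knowles, H.-T. Yau, J. Yin, The local semicircle law for a general class of random matrices, *Electron. J. Probab.* 18 (2013).

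[EPRSY] L. Erdős, S. Péché, J. Ramírez, B. Schlein, H.-T. Yau, Bulk universality for Wigner matrices, *Comm. Pure Appl. Math.* 63 (2010).

[JCL] J. H. Jung, H. W. Chung, J. O. Lee, Detection problems in the spiked matrix models, arXiv:2301.05331.

[JO] I. M. Johnstone, A. Onatski, Testing in high-dimensional spiked models, arXiv:1509.07269.

[KY] A. Knowles, J. Yin, Anisotropic local laws for random matrices, *Probab. Theory Related Fields* 169 (2017).

[LP] A. Lytova, L. Pastur, Central limit theorem for linear eigenvalue statistics of random matrices with independent entries, *Ann. Probab.* 37 (2009).

[MRZ] A. Montanari, D. Reichman, O. Zeitouni, On the limitation of spectral methods: from the Gaussian hidden clique problem to rank one perturbations of Gaussian tensors, *NeurIPS* (2015).

[OMH] A. Onatski, M. Moreira, M. Hallin, Asymptotic power of sphericity tests for high-dimensional data, *Ann. Statist.* 41 (2013); Signal detection in high dimension: the multispiked case, *Ann. Statist.* 42 (2014).

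[PWBM] A. Perry, A. Wein, A. Bandeira, A. Moitra, Optimality and sub-optimality of PCA I: spiked random matrix models, *Ann. Statist.* 46 (2018).

[TV] T. Tao, V. Vu, Random matrices: universality of local eigenvalue statistics, *Acta Math.* 206 (2011).
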